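\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Temporal weights and measures as initial vorticity]{Well-posedness with temporal weights for planar Navier--Stokes flows with Dirichlet boundary conditions and measures as initial vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

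\begin{abstract}
We prove global existence, uniqueness and continuous dependence for the two-dimensional Navier--Stokes equations with no-slip or inhomogeneous Dirichlet boundary conditions when the initial vorticity is an arbitrary finite measure. The measure may have infinitely many atoms, which need not be small. The boundary may be rough, and no compatibility of the tangential velocity is required at the initial time. Uniqueness holds among all mild solutions for which $t^{1/4}\|u(t)\|_{L_4}$ is bounded near $t=0$. This carries the theorem of Gallagher and Gallay over from the plane to domains. The proof combines the smoothing effect in temporally weighted spaces with rescaling, rigidity properties of the Lamb--Oseen vortex and an energy argument.
\end{abstract}

\maketitle

\section{Introduction}

Planar flows that start from point vortices or vortex sheets are among the oldest objects of fluid mechanics. Their initial vorticity is a finite measure. Such data are critical for the scaling of the Navier--Stokes equations, and a point vortex has infinite energy. We study these flows in the presence of walls, i.e., we consider
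\begin{alignat}{3}
\partial_t u-\Delta u+(u\cdot\nabla)u+\nabla p&=0, &\qquad& x\in\Omega, &\quad& t>0,\nonumber\\
\dv u&=0, && x\in\Omega, && t>0,\label{NS}\\
u&=g, && x\in\Gamma, && t>0,\nonumber\\
u(0,x)&=u_0(x), && x\in\Omega, &&\nonumber
\end{alignat}
on an open set $\Omega\subset\R^2$ with boundary $\Gamma$. The main case is the no-slip condition $g=0$.

For $\Omega=\R^2$ the problem is solved. Cottet \cite{Cot86} and Giga, Miyakawa $\&$ Osada \cite{GMO88} constructed global solutions for every finite measure. Uniqueness was shown in \cite{GMO88} and by Kato \cite{Kat94} if the atomic part is small. Gallay $\&$ Wayne \cite{GW05} treated one Dirac mass of any size, see also \cite{GGL05}, and Gallagher $\&$ Gallay \cite{GG05} finally obtained uniqueness for all finite measures. Another proof is given in \cite{BM14}.

These works rest on the scalar equation for the vorticity, with its maximum principle and its $L_1$-bound. At a no-slip wall vorticity is created, and both tools are lost. Moreover, the velocity induced by a vortex slips along $\Gamma$, so that the data are incompatible at $t=0$. Results under smallness assumptions on the measure or on its singular part are due to Miyakawa $\&$ Yamada \cite{MY92} for bounded domains, to Kozono $\&$ Yamazaki \cite{KY95} for exterior domains and to Abe \cite{Abe21} for the half-plane. Recently Dalibard $\&$ Gallay \cite{DG26} solved the problem for a single point vortex of arbitrary circulation in the half-plane, with uniqueness among the solutions that are close to a Lamb--Oseen vortex for small times; see also \cite{WYZ26}. To our knowledge, the problem has remained open for general measures and general domains, and so has uniqueness without such a closeness assumption.

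We settle these questions. In every simply connected domain $\Omega\neq\R^2$ and in every bounded Lipschitz domain, each finite measure generates a global solution of \eqref{NS}. It is the only mild solution with
\begin{equation}\label{class}
\sup_{0<t\le T}t^{1/4}\|u(t)\|_{L_4(\Omega)}<\infty ,
\end{equation}
and this supremum may have any size. In fact we prove a theorem on arbitrary open sets which also allows for moving walls and for perturbations of $u_0$ of finite energy.

Temporal weights are also used in the work \cite{MS12} of Meyries $\&$ Schnaubelt, which builds on \cite{PS04}. They solve parabolic problems with inhomogeneous boundary data in the spaces $L_{p,\mu}$ defined by $t^{1-\mu}u\in L_p$. The weight lowers the initial regularity, it removes compatibility conditions, and it lets a weak norm at an early time control a strong norm later on, which gives compactness. Similar effects occur here. Let $v$ be a sum of Lamb--Oseen vortices on $\R^2$, placed at the large atoms. Then $w=u-v$ solves a problem with rough initial values and the incompatible boundary values $g-v$, and we look for $w$ in a weighted space. The theorems of \cite{MS12} themselves do not apply. The Stokes system is not covered by them, the linearization at $v$ has large coefficients of critical size, and a point vortex has $\|\nabla v(t)\|_2=ct^{-1/2}$, so that the scaling invariant weight forces $p=\infty$. We use the norm \eqref{class}, which goes back to Kato \cite{Kat84}.

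The assumptions and the theorems are stated in Section~2. Section~3 provides weighted estimates and a compactness lemma for the Stokes system, with constants that do not depend on $\Omega$. In Section~4 we show that two model problems on $\R^2$, a linear and a nonlinear one, have only the trivial solution. Here we rely on the uniqueness theorem and on a cancellation from \cite{GW05}. In Section~5 we return to $\Omega$. We invert the linearization at $v$ by rescaling, with a bound that is independent of the number of vortices, and this yields existence. An energy argument then shows that every solution in the class \eqref{class} enters the ball in which the fixed point was found. The splitting of the measure into finitely many atoms and a small rest follows \cite{GG05}. Rescaling combined with a rigidity theorem was used for related uniqueness problems in \cite{BM14} and \cite{GS19}.

\medskip

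\textbf{Notations.} The norm of $L_q$ is $\|\cdot\|_q$, the scalar product of $L_2$ is $(\cdot,\cdot)$, and $\|\omega_0\|$ is the total variation of a measure. We set $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $(u\otimes w)_{jk}=u_jw_k$ and $(\nabla u)_{jk}=\partial_ku_j$. The constants in $\lesssim$ are absolute unless a dependence is indicated.

\section{The assumptions and the results}

Let $\Omega\subset\R^2$ be open and nonempty. We assume $\Omega\ne\R^2$ unless the plane is admitted explicitly, and we put $d(y)=\dist(y,\Gamma)$. Let $\calD_\sigma$ be the space of smooth divergence free fields with compact support in $\Omega$. Its closures with respect to
$$\|\phi\|_2,\qquad \|\phi\|_2+\|\nabla\phi\|_2,\qquad \|\phi\|_4+\|\nabla\phi\|_2$$
are denoted by $H$, $V$ and $\widehat V$. Their elements are extended by $0$ to $\R^2$. Ladyzhenskaya's inequality
\begin{equation}\label{Lad}
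\|\phi\|_4^2\lesssim\|\phi\|_2\|\nabla\phi\|_2,\qquad \phi\in V,
\end{equation}
gives $V\subset\widehat V$. The Stokes operator $A$ is the nonnegative self-adjoint operator on $H$ with $D(A^{1/2})=V$ and $\|A^{1/2}\phi\|_2=\|\nabla\phi\|_2$, see Chapter~III of \cite{Soh01}. By duality, $S(t)=e^{-tA}$ maps $V'$ into $V$ for $t>0$. We regard $f\in L_2+L_{4/3}$ and $\dv F$ with $F\in L_2$ as the elements $\phi\mapsto\int f\cdot\phi$ and $\phi\mapsto-\int F:\nabla\phi$ of $V'$. In this way the pressure is eliminated.

For $0<T<\infty$ we use the weighted spaces
\begin{align*}
\E_T&:=\big\{u\in C((0,T];L_4(\Omega;\R^2))\,:\,\|u\|_{\E_T}:=\sup\nolimits_t t^{1/4}\|u(t)\|_4<\infty\big\},\\
\F_T&:=\big\{F\in C((0,T];L_2(\Omega;\R^{2\times2}))\,:\,\|F\|_{\F_T}:=\sup\nolimits_t t^{1/2}\|F(t)\|_2<\infty\big\}.
\end{align*}
They contain no condition on $\Gamma$. Fields on $\R^2$ are regarded as their elements by restriction. We set
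$$\Lambda F(t):=-\int_0^tS(t-s)\dv F(s)\D s,\qquad Q(u,w):=\Lambda(u\otimes w).$$
The definitions of $H$, $V$, $S$, $\E_T$, $\F_T$ and $\Lambda$ also make sense for $\Omega=\R^2$.

Let $K(x)=x^\perp/(2\pi|x|^2)$ and $G(\xi)=(4\pi)^{-1}e^{-|\xi|^2/4}$. The Lamb--Oseen vortex at $y$ is
$$v_y(t,x):=K(x-y)\big(1-e^{-|x-y|^2/4t}\big),\qquad \curl v_y(t,x)=t^{-1}G\big((x-y)/\sqrt t\big).$$
It is divergence free, it solves the heat equation, and $\dv(v_y\otimes v_y)$ is a gradient. Further,
\begin{equation}\label{Oseen}
|\nabla^kv_y(t,x)|\lesssim_k(\sqrt t+|x-y|)^{-1-k},\qquad \|v_y(t)\|_{L_4(\R^2\setminus B(y,r))}\lesssim(\sqrt t+r)^{-1/2}
\end{equation}
for $k\in\N_0$ and $r\ge0$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$. For $y\in\Omega$ we define the localized point vortex
$$k_y(x):=\chi_y(x)K(x-y),\qquad \chi_y(x):=\chi\big(|x-y|/d(y)\big).$$
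It is divergence free, $\|k_y\|_{4/3}\lesssim d(y)^{1/2}$, and $y\mapsto k_y$ is continuous in $L_{4/3}$. Our assumption on the data reads as follows.

\begin{itemize}
\item[\textbf{(D)}] We are given a finite signed Borel measure $\omega_0$ on $\Omega$, a field $a\in H$ and a field $b\in C^1([0,\infty);W_2^1(\R^2;\R^2))$ with $\dv b=0$ on $\Omega$. The boundary values $g$ are those of $b$, and
$$u_0=b(0)+a+\int_\Omega k_y\D\omega_0(y).$$
\end{itemize}

The no-slip condition corresponds to $b=0$. Since $a\in H$ is arbitrary, the tangential part of $u_0$ on $\Gamma$ is not tied to $g$. The Stokes flow belonging to the triple $(\omega_0,a,b)$ is
\begin{equation}\label{uS}
u_S(t):=S(t)a+\int_\Omega S(t)k_y\D\omega_0(y)+b(t)-\int_0^tS(t-s)b'(s)\D s-\Lambda(\nabla b)(t).
\end{equation}
We show in Lemma~\ref{free} that $u_S\in\E_T$ for all $T$. A \textsl{mild solution} of \eqref{NS} on $(0,T]$ is a function $u\in\E_T$ with
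\begin{equation}\label{mild}
u=u_S+Q(u,u).
\end{equation}
It is \textsl{global} if this holds for every $T$. We can now state the main result.

\begin{thm}\label{main}
Let $\Omega\neq\R^2$ be open and assume \emph{(D)}. Then the following holds.
\begin{itemize}
\item[(a)] There is a global mild solution $u$ of \eqref{NS}. Every mild solution on an interval $(0,T]$ is the restriction of $u$.
\item[(b)] We have $u(t)-b(t)\in\widehat V$ for a.e.\ $t>0$, and $u(t)\to u_0$ in $L_1(\Omega\cap B)$ as $t\to0$ for each ball $B$. All divergence free $\phi\in C_c^\infty((0,\infty)\times\Omega;\R^2)$ satisfy
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Omega u\cdot(\partial_t\phi+\Delta\phi)+(u\otimes u):\nabla\phi\D x\D t=0.
\end{equation}
\item[(c)] As $t\to0$, we have $\|u(t)-u_S(t)\|_2\to0$ and $t^{1/4}\|u(t)-K*e^{t\Delta}\omega_0\|_{L_4(\Omega)}\to0$.
\item[(d)] For every $T>0$ there are $C,\eta_0>0$, depending on the data, such that the solution $\wt u$ for $(\wt\omega_0,\wt a,b)$ satisfies $\|u-\wt u\|_{\E_T}\le C\eta$ whenever $\eta:=\|\omega_0-\wt\omega_0\|+\|a-\wt a\|_2\le\eta_0$.
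\end{itemize}
\end{thm}

For the classical formulation, let $G_\Omega$ be the Dirichlet Green function of $\Omega$, with the sign $\Delta_xG_\Omega(\cdot,y)=\delta_y$. The Biot--Savart law
$$K_\Omega\omega_0:=\int_\Omega\nabla_x^\perp G_\Omega(\cdot,y)\D\omega_0(y)$$
produces a velocity with vorticity $\omega_0$.

\begin{cor}\label{BS}
Let $\Omega\ne\R^2$ be a simply connected domain or a bounded Lipschitz domain. Let $\omega_0$ be any finite signed measure on $\Omega$, $a_0\in H$ and $g=0$. Then $u_0=K_\Omega\omega_0+a_0$ satisfies \emph{(D)} with $b=0$, so that Theorem~\ref{main} applies. If $\Omega$ is bounded, then $u$ is the only function in $L_{2,\loc}((0,\infty);V)$ which belongs to $\E_T$ for all $T$, satisfies \eqref{weak} and tends to $u_0$ in the sense of distributions as $t\to0$.
\end{cor}

The half-plane is included. In a domain with holes, $a_0$ can be used to prescribe the circulations. The weighted bound \eqref{class} is part of the uniqueness statements, and we make no claim about solutions that violate it.

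The existence proof is based on a linear result. We call $v=\sum_{i=1}^N\alpha_iv_{x_i}$, where $N\in\N_0$ and $x_i\in\Omega$, an \textsl{$(m,\rho)$-configuration} if
$$\sum\nolimits_i|\alpha_i|\le m,\qquad d(x_i)\ge\rho,\qquad |x_i-x_j|\ge2\rho\quad\text{for } i\ne j.$$
The linearization of \eqref{mild} at $v$ involves the operator $\calL_vw:=Q(v,w)+Q(w,v)$.

\begin{thm}\label{lin}
For every $m>0$ there are $\theta_m>0$ and $C_m\ge1$ with the following property. If $\Omega\ne\R^2$ is open, $v$ is an $(m,\rho)$-configuration and $0<T\le\theta_m\rho^2$, then $I-\calL_v$ is invertible on $\E_T$, and its inverse has norm at most $C_m$.
\end{thm}

The norm of $\calL_v$ need not become small as $T\to0$. It is essential that $C_m$ does not depend on $N$, since $N$ will be chosen in dependence on $C_m$.

\section{The Stokes problem with temporal weights}

The spectral theorem, \eqref{Lad} and duality yield
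\begin{align}
\|S(t)f\|_2+t^{1/4}\|S(t)f\|_4+t^{1/2}\|\nabla S(t)f\|_2&\lesssim\min\big\{\|f\|_2,\ t^{-1/4}\|f\|_{4/3}\big\},\label{S1}\\
\|A^\beta S(t)\dv F\|_2&\lesssim t^{-1/2-\beta}\|F\|_2,\qquad 0\le\beta\le1/2.\label{S2}
\end{align}
In particular, $\|S(t)\dv F\|_4\lesssim t^{-3/4}\|F\|_2$. Interpolating the extension by $0$ on $H$ and $V$, and using Sobolev's embedding on $\R^2$, we further have
\begin{equation}\label{interp}
\|\phi\|_{\dot H^{3/4}(\R^2)}\lesssim\|A^{3/8}\phi\|_2,\qquad \|\phi\|_4\lesssim\|\phi\|_2^{1/3}\|\phi\|_{\dot H^{3/4}(\R^2)}^{2/3}.
\end{equation}
The first lemma contains the smoothing effect of the weighted setting.

\begin{lem}\label{duh}
Let $\Omega\subset\R^2$ be open, possibly $\Omega=\R^2$. Let $\|F\|_{\F_T}\le1$ and $z=\Lambda F$. Then $z\in\E_T$, and for $0<t\le T$, $0<h\le\min\{t,T-t\}$ and $\phi\in V$ we have
\begin{gather}
\|z(t)\|_2+t^{1/4}\|z(t)\|_4+t^{3/8}\|z(t)\|_{\dot H^{3/4}}\lesssim1,\qquad\|z(t+h)-z(t)\|_2\lesssim(h/t)^{3/8},\label{smooth}\\
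|(z(t),\phi)|\le2\sqrt t\,\|\nabla\phi\|_2.\label{neg}
\end{gather}
For each $\eps>0$ it holds $z\in L_2(\eps,T;V)\cap W_2^1(\eps,T;V')$ and
\begin{equation}\label{energy}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|z\|_2^2+\|\nabla z\|_2^2=(F,\nabla z)\qquad\text{a.e.}
\end{equation}
All divergence free $\phi\in C_c^\infty([0,T)\times\Omega;\R^2)$ satisfy
\begin{equation}\label{vw}
\int_0^T\!\!\int_\Omega z\cdot(\partial_t\phi+\Delta\phi)+F:\nabla\phi\D x\D t=0.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{S2}, for $\beta\in\{0,3/8\}$ we have $\|A^\beta z(t)\|_2\lesssim\int_0^t(t-s)^{-1/2-\beta}s^{-1/2}\D s\lesssim t^{-\beta}$. With \eqref{interp} this gives the first part of \eqref{smooth}. The second part follows from
$$z(t+h)-z(t)=(S(h)-I)z(t)-\int_t^{t+h}S(t+h-s)\dv F(s)\D s$$
and $\|(S(h)-I)\phi\|_2\le h^{3/8}\|A^{3/8}\phi\|_2$. Now \eqref{interp} shows that $z$ is continuous in $L_4$. Since $\|\nabla S(\tau)\phi\|_2\le\|\nabla\phi\|_2$, we obtain \eqref{neg} from $(z(t),\phi)=\int_0^t(F(s),\nabla S(t-s)\phi)\D s$.

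On $(\eps,T)$, $z$ is the variational solution of $z'+Az=-\dv F\in L_2(\eps,T;V')$ with initial value $z(\eps)\in H$. This gives the stated regularity and \eqref{energy}. We test this equation with $\phi$ and let $\eps\to0$. The term at $t=\eps$ disappears by \eqref{neg}, and \eqref{vw} follows.
\end{proof}

Hence there is an absolute constant $c_1$ such that
\begin{equation}\label{bil}
\|Q(u,w)\|_{\E_T}\le c_1\|u\|_{\E_T}\|w\|_{\E_T}.
\end{equation}
For $\lambda>0$ and $x_0\in\Omega$, the \textsl{rescaling}
\begin{equation}\label{scal}
u\mapsto\lambda u(\lambda^2t,x_0+\lambda x)
\end{equation}
replaces $\Omega$ by $(\Omega-x_0)/\lambda$ and $T$ by $T/\lambda^2$. It preserves the norm of $\E_T$, it commutes with $Q$, and it maps $v_y$ to $v_{(y-x_0)/\lambda}$. The next lemma allows us to pass to the limit $\lambda\to0$. We write $\Lambda_0$ for the operator $\Lambda$ on $\R^2$.

\begin{lem}\label{comp}
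Let $\Omega_n$ be open sets containing $B(0,R_n)$, where $R_n\to\infty$. Let $F_n$ be bounded in $\F_1(\Omega_n)$, and let $z_n=\Lambda F_n$ be formed on $\Omega_n$. Then there are $z\in\E_1(\R^2)$ and a subsequence such that $z_n(t)\to z(t)$ in $L_{4,\loc}(\R^2)$ for all $t\in(0,1]$. Suppose that, along this subsequence, $F_n(t)\to F(t)$ in $L_{2,\loc}(\R^2)$ for all $t\in(0,1]$ and some $F\in\F_1(\R^2)$. Then $z=\Lambda_0F$.
\end{lem}

\begin{proof}
By \eqref{smooth} and \eqref{interp}, on each interval $[\eps,1]$ the $z_n$ are bounded in $H^{3/4}(\R^2)$ and equicontinuous in $L_4$. The embedding of $H^{3/4}(\R^2)$ into $L_4(B(0,R))$ is compact. So the Arzel\`a--Ascoli theorem and a diagonal argument give the subsequence. The limit inherits \eqref{smooth} up to a constant, and thus $z\in\E_1(\R^2)$.

By dominated convergence, $z$ and $F$ satisfy \eqref{vw} on $\R^2$. Hence $y=z-\Lambda_0F$ is bounded in $L_2(\R^2)$, divergence free, and satisfies \eqref{vw} with $F=0$. Taking $\phi=\nabla^\perp\psi$, we see that $\curl y\in L_\infty(0,1;H^{-1}(\R^2))$ solves the heat equation with initial value $0$. Therefore $\curl y=0$. So $y(t)$ is harmonic and belongs to $L_2$, i.e., $y=0$.
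\end{proof}

We next describe the Stokes flow for small times. Let $\alpha_i\delta_{x_i}$, $i=1,2,\dots$, be the atoms of $\omega_0$, with distinct points $x_i$, and put
$$v^N:=\sum_{i\le N}\alpha_iv_{x_i},\qquad \eps_N:=\sum_{i>N}|\alpha_i|,\qquad N\in\N_0.$$
If there are only finitely many atoms, the sums run over these. In any case $\eps_N\to0$.

\begin{lem}\label{free}
Assume \emph{(D)}. Then $u_S\in\E_T$ for every $T$, and $\|u_S\|_{\E_T}\lesssim\|a\|_2+\|\omega_0\|$ if $b=0$. The function $u_S$ has the properties in Theorem~\ref{main}(b), where the quadratic term in \eqref{weak} is omitted. Moreover,
\begin{gather}
\lim_{t\to0}\,t^{1/4}\|u_S(t)-K*e^{t\Delta}\omega_0\|_{L_4(\Omega)}=0,\label{as1}\\
\limsup_{t\to0}\,t^{1/4}\|u_S(t)-v^N(t)\|_{L_4(\Omega)}\lesssim\eps_N.\label{as2}
\end{gather}
\end{lem}

\begin{proof}
\textbf{(I)} We fix $y\in\Omega$ and write $d=d(y)$. Since $\chi_y$ is radial about $y$, the field $\wt v(t)=\chi_yv_y(t)$ belongs to $\calD_\sigma$. It tends to $k_y$ in $L_{4/3}$ as $t\to0$. The function
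$$f:=(\partial_t-\Delta)\wt v=-2(\nabla\chi_y\cdot\nabla)v_y-v_y\Delta\chi_y$$
satisfies $\|f(t)\|_2\lesssim d^{-2}$ by \eqref{Oseen}. We have $r(t):=\wt v(t)-S(t)k_y=\int_0^tS(t-s)f(s)\D s$. So \eqref{S1} yields
$$\|r(t)\|_2+t^{1/4}\|r(t)\|_4+t^{1/2}\|\nabla r(t)\|_2\lesssim t/d^2.$$
We use this estimate and \eqref{Oseen} if $t\le d^2$. If $t\ge d^2$, we apply \eqref{S1} with $t^{-1/4}\|k_y\|_{4/3}\lesssim1$. For all $t>0$ it follows that
\begin{gather}
t^{1/4}\|S(t)k_y\|_4+t^{1/2}\|\nabla S(t)k_y\|_2\lesssim1,\label{k1}\\
t^{1/4}\|S(t)k_y-v_y(t)\|_4\lesssim\min\{1,(t/d^2)^{1/4}\}.\label{k2}
\end{gather}
The same two cases show that $S(t)k_y-k_y$ is bounded in $L_1(B)$, uniformly in $t$ and $y$, and tends to $0$ there as $t\to0$, for each ball $B$.

\textbf{(II)} By \eqref{k1}, the integral over $y$ in \eqref{uS} converges in $\widehat V$, is continuous in $t>0$, and has $\E_T$-norm $\lesssim\|\omega_0\|$. By dominated convergence it solves the Stokes system weakly and tends to $\int k_y\D\omega_0(y)$ in $L_1(B)$.

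From \eqref{S1} and the density of $V$ in $H$ we get $\|S(\cdot)a\|_{\E_T}\lesssim\|a\|_2$ and $t^{1/4}\|S(t)a\|_4\to0$. Since $b'\in C([0,T];L_2)$ and $\|\nabla b\|_{\F_T}=O(\sqrt T)$, the last two terms in \eqref{uS} are covered by \eqref{S1} and Lemma~\ref{duh}. They belong to $\E_T$, take values in $V$ a.e., and tend to $0$ in $L_2$ and $L_4$ as $t\to0$. Their sum solves $w'+Aw=-b'+\Delta b$. This proves the first assertions. As $\int v_y(t)\D\omega_0(y)=K*e^{t\Delta}\omega_0$, we obtain \eqref{as1} from \eqref{k2} and dominated convergence.

\textbf{(III)} The atoms with $i>N$ contribute at most $C\eps_N$ to \eqref{as2}. For the non-atomic part $\nu$ of $\omega_0$ we argue as in \cite{GMO88}. The Hardy--Littlewood--Sobolev inequality gives
$$t^{1/4}\|K*e^{t\Delta}\nu\|_4\lesssim t^{1/4}\|e^{t\Delta}\nu\|_{4/3}\le\|\nu\|^{3/4}\big(t\|e^{t\Delta}\nu\|_\infty\big)^{1/4}.$$
For every $R>0$ we have $t\|e^{t\Delta}\nu\|_\infty\le\sup_x|\nu|(B(x,R\sqrt t))+e^{-R^2/4}\|\nu\|$. The supremum tends to $0$ with $t$, because $\nu$ is finite and has no atoms. Letting $R\to\infty$, we deduce \eqref{as2}.
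\end{proof}

\section{The model problems}

In this section $\Omega=\R^2$ and $v=\alpha v_0$ is a single vortex at the origin, with any $\alpha\in\R$. We consider the equation
\begin{equation}\label{model}
z=\Lambda_0F,\qquad F=v\otimes z+z\otimes v+\kappa\,z\otimes z,
\end{equation}
in the linear case $\kappa=0$ and in the nonlinear case $\kappa=1$.

\begin{prop}\label{rigid}
Let $\alpha\in\R$ and $\kappa\in\{0,1\}$. If $z\in\E_1(\R^2)$ solves \eqref{model}, then $z=0$.
\end{prop}

The constants in this section may depend on $\alpha$, on $\|z\|_{\E_1}$ and on the order of the derivatives involved. The rescalings \eqref{scal} with $x_0=0$ and $\lambda\le1$ preserve \eqref{model} and do not increase $\|z\|_{\E_1}$. It therefore suffices to prove scale invariant bounds at $t=1$. On the plane, $S(t)\dv$ is the convolution with a kernel $O(t)$ satisfying
\begin{equation}\label{ker}
|\nabla^kO(t,x)|\lesssim(\sqrt t+|x|)^{-3-k},
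\end{equation}
see Chapter~11 of \cite{Lem02}. We first show that $z$ is smooth and that its vorticity is bounded in $L_1$.

\begin{lem}\label{reg}
In the situation of Proposition~\ref{rigid}, for $0<t\le1$ and $k\in\N_0$ we have
$$\|\nabla^kz(t)\|_\infty\lesssim t^{-(k+1)/2},\qquad\|z(t)\|_1\lesssim t^{1/2},\qquad\|F(t)\|_1+\|\nabla z(t)\|_1\lesssim1.$$
\end{lem}

\begin{proof}
\textbf{(I)} We say that a field $w$ has property $(q)$ if $\|w(t)\|_q\lesssim t^{1/q-1/2}$. The vortex $v$ has it for $q>2$, and $z$ has it for $q=4$. Suppose that $z$ has $(q_1)$, that $z$ and $v$ have $(q_2)$, and that $1/r=1/q_1+1/q_2\in(0,1]$. Then $\|F(s)\|_r\lesssim s^{1/r-1}$. For $0\le1/r-1/q<1/2$, Young's inequality and \eqref{ker} give
$$\|z(t)\|_q\lesssim\int_0^t(t-s)^{-\frac12-\frac1r+\frac1q}s^{\frac1r-1}\D s\lesssim t^{\frac1q-\frac12}.$$
The choice $(q_1,q_2)=(4,4)$ yields $(2)$ and $(8)$ for $z$. The choices $(8,8)$, $(2,4)$ and $(4/3,4)$ then yield $(\infty)$, $(4/3)$ and $(1)$, in this order. The last step also gives $\|F(t)\|_1\lesssim1$.

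\textbf{(II)} For $\beta\in\frac12\N_0$ and $\tau\le1$, \eqref{ker} and interpolation imply the bound $\|O(\tau)*f\|_{C^{\beta+1/2}}\lesssim\tau^{-3/4}\|f\|_{C^\beta}$ in the H\"older spaces. Suppose that $z$ is bounded in $C^\beta$ on each interval $[t_0,1]$ with $t_0>0$. Then the same is true for $F$, and
$$z(t)=e^{(t-t_0)\Delta}z(t_0)-\int_{t_0}^tO(t-s)*F(s)\D s$$
shows that $z$ is bounded in $C^{\beta+1/2}$ on $[2t_0,1]$. Induction and scaling give the first assertion.

\textbf{(III)} The Gagliardo--Nirenberg inequality yields $\|\nabla z(s)\|_{4/3}\lesssim\|z(s)\|_1^{3/4}\|\nabla^4z(s)\|_\infty^{1/4}\lesssim s^{-1/4}$. Hence
$$\|\nabla F(s)\|_1\lesssim(\|v(s)\|_4+\|z(s)\|_4)\|\nabla z(s)\|_{4/3}+\|\nabla v(s)\|_\infty\|z(s)\|_1\lesssim s^{-1/2}.$$
We put the derivative on the kernel for $s<t/2$ and on $F$ for $s>t/2$, and obtain
\[\|\nabla z(t)\|_1\lesssim\int_0^{t/2}(t-s)^{-1}\D s+\int_{t/2}^t(t-s)^{-1/2}s^{-1/2}\D s\lesssim1.\qedhere\]
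\end{proof}

For the nonlinear case we use the following theorem of Gallay $\&$ Wayne \cite{GW05}, see also \cite{GGL05}.

\begin{thm}\label{GW}
Let $\omega\in C((0,T);L_1(\R^2)\cap L_\infty(\R^2))$ solve $\partial_t\omega+(K*\omega)\cdot\nabla\omega=\Delta\omega$. Assume that $\|\omega(t)\|_1$ is bounded on $(0,T)$ and that $\omega(t)\to\alpha\delta_0$ weakly$^*$ in the dual of $C_0(\R^2)$ as $t\to0$. Then $\omega(t,x)=\alpha t^{-1}G(x/\sqrt t)$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{rigid}]
The field $z(t)$ is divergence free and belongs to $L_2$. So it suffices to show that $\curl z=0$. By Lemma~\ref{reg} and the continuity of $z$ in $L_2$, all spatial derivatives of $z$ are continuous on $(0,1]\times\R^2$. The vorticity equations below thus hold classically.

\textbf{(I)} Let $\kappa=1$, $U=v+z$ and $\omega=\curl U$. Then $\partial_t\omega+U\cdot\nabla\omega=\Delta\omega$. Since $U(t)\in L_4$ is divergence free and $\omega(t)\in L_{4/3}$, we have $U=K*\omega$. By Lemma~\ref{reg}, $\omega$ is bounded in $L_1$, and $\omega$ and $U\omega$ are bounded in $L_1\cap L_\infty$ on each interval $[t_0,1]$. Duhamel's formula from $t_0$ then shows that $\omega$ is continuous in $L_1\cap L_\infty$. As $t\to0$, we have $\|z(t)\|_1\to0$. So $\curl z(t)$ tends to $0$ in the sense of distributions, and also weakly$^*$ because it is bounded in $L_1$. Theorem~\ref{GW} yields $\omega=\curl v$, as required.

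\textbf{(II)} From now on let $\kappa=0$ and $\xi=x/\sqrt t$. We claim that
\begin{equation}\label{dec}
|z(t,x)|\lesssim t^{-1/2}(1+|\xi|)^{-j},\qquad j=0,1,2,3.
\end{equation}
The case $j=0$ is contained in Lemma~\ref{reg}. If \eqref{dec} holds for $j-1$, where $1\le j\le3$, then $|F(s,y)|\lesssim s^{j/2-1}|y|^{-j}$ by \eqref{Oseen}. Let $t=1$ and $|x|\ge1$. We split the convolution at $|y|=|x|/2$ and obtain from \eqref{ker} that
$$|z(1,x)|\lesssim|x|^{-3}\sup_s\|F(s)\|_1+|x|^{-j}\int_0^1(1-s)^{-1/2}s^{j/2-1}\D s\lesssim|x|^{-j}.$$
This proves \eqref{dec}. On unit balls $B$ we have the interpolation inequality
\begin{equation}\label{LK}
\|\nabla^lf\|_{L_\infty(B)}\lesssim\|f\|_{L_\infty(B)}^{1-l/k}\|f\|_{C^k(B)}^{l/k},\qquad 0\le l<k.
\end{equation}
Taking $l=1$ and $k=6$, we see that $\omega:=\curl z$ satisfies $|\omega|\lesssim t^{-1}(1+|\xi|)^{-5/2}$.

\textbf{(III)} We improve this to Gaussian decay. Let $P=\partial_t-\Delta+v\cdot\nabla$. Then
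\begin{equation}\label{vort}
P\omega=-z\cdot\nabla\curl v .
\end{equation}
The functions $h_1=t^{-1}e^{-|\xi|^2/6}$ and $h_2=t^{1/8}|x|^{-5/2}$ are radial, and hence annihilated by $v\cdot\nabla$. For $|\xi|\ge8$ we compute
$$Ph_1=\frac1{3t}\Big(\frac{|\xi|^2}6-1\Big)h_1\ge\frac{h_1}t,\qquad Ph_2=\Big(\frac1{8t}-\frac{25}{4|x|^2}\Big)h_2\ge0.$$
On the other hand, $|P\omega|\lesssim t^{-2}|\xi|e^{-|\xi|^2/4}\lesssim h_1/t$. Let $t_0\in(0,1)$. By Step~(II) we have $|\omega|\lesssim h_1$ for $|\xi|\le8$ and $|\omega|\lesssim t_0^{1/8}h_2$ at $t=t_0$, and $\omega$ tends to $0$ uniformly on $[t_0,1]$ as $|x|\to\infty$. The maximum principle on the set $\{t_0\le t\le1,\ |\xi|\ge8\}$ gives
$$|\omega|\le C(h_1+t_0^{1/8}h_2)$$
there, with $C$ independent of $t_0$. Letting $t_0\to0$, we conclude that $|\omega|\lesssim h_1$ everywhere.

\textbf{(IV)} We put $\tau=\log t\le0$, $\zeta(\tau,\xi)=t\,\omega(t,x)$ and $Z(\tau,\xi)=\sqrt t\,z(t,x)$. By Step~(III) and \eqref{LK} with large $k$, the function $\zeta$ and its first two spatial derivatives are bounded by $Ce^{-|\xi|^2/7}$, uniformly in $\tau$. So $I(\tau):=\int\zeta^2G^{-1}\D\xi$ is bounded, and the following computations are justified. Equation \eqref{vort} becomes
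$$\partial_\tau\zeta=\dv\big(G\nabla(\zeta/G)\big)-\alpha\,v_0(1,\cdot)\cdot\nabla\zeta+\tfrac\alpha2\,G\,\xi\cdot Z.$$
We multiply by $\zeta/G$ and integrate. As observed in \cite{GW05}, both terms containing $\alpha$ drop out. For the first one this holds because $v_0(1,\cdot)/G$ is divergence free. For the second one we use $\zeta Z^\perp=(Z\cdot\nabla)Z-\frac12\nabla|Z|^2$ and \eqref{dec}, which give
$$\int\zeta\,\xi\cdot Z\D\xi=\int\zeta Z^\perp\cdot\xi^\perp\D\xi=-\int Z\cdot Z^\perp\D\xi=0.$$
Moreover, $\int\zeta\D\xi=0$ since $\zeta=\curl Z$ and $Z\in W_1^1(\R^2)$. Poincar\'e's inequality for the Gaussian measure $G\D\xi$ now yields
$$I'(\tau)=-2\int|\nabla(\zeta/G)|^2G\D\xi\le-I(\tau).$$
Thus $I(\tau)\le e^{\tau_0-\tau}I(\tau_0)$ for all $\tau_0<\tau$. Letting $\tau_0\to-\infty$, we obtain $\zeta=0$.
\end{proof}

\section{The general problem on a domain}

We start with two consequences of \eqref{Oseen} for an $(m,\rho)$-configuration $v$. First, for $w\in L_4(\Omega)$ and $R\ge1$, H\"older's inequality gives
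\begin{equation}\label{tail}
\|v(t)\otimes w\|_2\lesssim m\,t^{-1/4}\Big(\max_i\|w\|_{L_4(\Omega\cap B(x_i,R\sqrt t))}+R^{-1/2}\|w\|_4\Big).
\end{equation}
Second, $\dv(v_y\otimes v_y)$ is a gradient and $v_y(t)\otimes v_y(t)\in L_2$, so that it vanishes as an element of $V'$. For $i\neq j$, each point has distance at least $\rho$ from $x_i$ or from $x_j$. Hence
\begin{equation}\label{cross}
\dv(v\otimes v)=\dv F_v\ \text{ in }V',\qquad F_v:=\sum_{i\ne j}\alpha_i\alpha_j\,v_{x_i}\otimes v_{x_j},\qquad\|F_v(t)\|_2\lesssim m^2\rho^{-1/2}t^{-1/4}.
\end{equation}
In particular, $\|Q(v,v)\|_{\E_T}\to0$ as $T\to0$.

\begin{proof}[Proof of Theorem~\ref{lin}]
\textbf{(I)} We show that there are $\theta_m$ and $C_m$ such that
\begin{equation}\label{apriori}
\|w\|_{\E_T}\le C_m\|w-\calL_vw\|_{\E_T}
\end{equation}
for all $\Omega$, $v$ and $T$ as in the theorem and all $w\in\E_T$. Otherwise we find open sets $\Omega_n$, $(m,\rho_n)$-configurations $v_n$, times $T_n\le\rho_n^2/n$ and functions $w_n$ of norm $1$ in $\E_{T_n}$ such that $f_n:=w_n-\calL_{v_n}w_n$ tends to $0$ in norm. Lemma~\ref{duh} and \eqref{tail} give
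$$1\le\|f_n\|_{\E_{T_n}}+c_0m\Big(\sup_{t\le T_n}\max_i\,t^{1/4}\|w_n(t)\|_{L_4(\Omega_n\cap B(x_{n,i},R\sqrt t))}+R^{-1/2}\Big)$$
with an absolute constant $c_0$, where $x_{n,i}$ are the centers of $v_n$. We fix $R\ge1$ with $c_0mR^{-1/2}\le1/4$. For large $n$ there are then a time $t_n\le T_n$ and a center $y_n$ at which the expression under the supremum is at least $(2c_0m)^{-1}$.

We apply \eqref{scal} with $x_0=y_n$ and $\lambda=\sqrt{t_n}$, restrict to $(0,1]$ and keep the notation. Now $\Omega_n\supset B(0,\sqrt n)$, and
\begin{equation}\label{lower}
\|w_n(1)\|_{L_4(B(0,R))}\ge(2c_0m)^{-1}.
\end{equation}
One vortex of $v_n$ sits at $0$, and along a subsequence its circulation converges to some $\alpha$. The other centers lie outside $B(0,2\sqrt n)$, and the moduli of their circulations add up to at most $m$. So $v_n(t)\to v(t):=\alpha v_0(t)$ locally uniformly, by \eqref{Oseen}.

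We apply Lemma~\ref{comp} to $z_n=w_n-f_n=\Lambda(v_n\otimes w_n+w_n\otimes v_n)$. Along a further subsequence, $z_n(t)$ and hence $w_n(t)$ converge in $L_{4,\loc}$ to $z(t)$, where $z\in\E_1(\R^2)$. The products then converge in $L_{2,\loc}$, and so $z$ solves \eqref{model} with $\kappa=0$. Proposition~\ref{rigid} gives $z=0$, which contradicts \eqref{lower}.

\textbf{(II)} For $s\in[0,1]$, also $sv$ is an $(m,\rho)$-configuration. Thus \eqref{apriori} holds for all operators $I-s\calL_v=I-\calL_{sv}$. The method of continuity shows that $I-\calL_v$ is invertible.
\end{proof}

The next proposition is the key to uniqueness. It contains no smallness assumption.

\begin{prop}\label{short}
Assume \emph{(D)}. Let $u\in\E_T$ be any mild solution and $z=u-u_S$. Then
$$\|z(t)\|_2+t^{1/4}\|z(t)\|_4\to0\qquad\text{as }t\to0.$$
\end{prop}

\begin{proof}
We put $M=1+\|u\|_{\E_T}$ and $m=1+\|\omega_0\|$. Note that Lemma~\ref{duh} applies to $M^{-2}z=\Lambda(M^{-2}u\otimes u)$.

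\textbf{(I)} We show that for each atom $x_i$ and each $R\ge1$,
\begin{equation}\label{local}
t^{1/4}\|z(t)\|_{L_4(\Omega\cap B(x_i,R\sqrt t))}\to0\qquad\text{as }t\to0.
\end{equation}
Let $t_n\to0$. Let $u_n$, $u_{S,n}$ and $z_n$ be the rescalings \eqref{scal} of $u$, $u_S$ and $z$ with $x_0=x_i$ and $\lambda=\sqrt{t_n}$. For $N\ge i$, the rescalings of $v^N$ converge locally uniformly to $v:=\alpha_iv_0$. Since $N$ is arbitrary, \eqref{as2} yields $u_{S,n}(t)\to v(t)$ in $L_{4,\loc}$ for all $t\in(0,1]$.

By Lemma~\ref{comp}, a subsequence of $z_n=Q(u_n,u_n)$ converges to a function $z_\infty\in\E_1(\R^2)$ with
$$z_\infty=\Lambda_0\big((v+z_\infty)\otimes(v+z_\infty)\big).$$
As $\Lambda_0(v\otimes v)=0$, this is \eqref{model} with $\kappa=1$. Hence $z_\infty=0$ by Proposition~\ref{rigid}. The convergence at $t=1$ proves \eqref{local}.

\textbf{(II)} Let $e(t)=\|z(t)\|_2^2$. This function is bounded and locally absolutely continuous on $(0,T]$. Since $u(t)\in L_4$ is divergence free and $z(t)\in V$ for a.e.\ $t$, we have $(z\otimes u,\nabla z)=0$. So \eqref{energy} reads
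\begin{equation}\label{en2}
\tfrac12e'+\|\nabla z\|_2^2=(u_S\otimes u,\nabla z).
\end{equation}
We fix $N$ and write $v=v^N$ and $r=u_S-v$. Then $v$ is an $(m,\rho)$-configuration for some $\rho>0$, and
$$u_S\otimes u=v\otimes v+v\otimes z+v\otimes r+r\otimes u.$$
By \eqref{cross} we may replace $v\otimes v$ by $F_v$ in \eqref{en2}. Young's inequality then gives
$$e'+\|\nabla z\|_2^2\le\|F_v+v\otimes z+v\otimes r+r\otimes u\|_2^2.$$
As $t\to0$, we have $t^{1/2}\|F_v\|_2\to0$ by \eqref{cross}. Also $t^{1/2}\|v\otimes z\|_2\to0$ by \eqref{tail} and \eqref{local}, because $R$ is arbitrary. Finally, \eqref{as2} implies
$$\limsup_{t\to0}\,t^{1/2}\|v\otimes r+r\otimes u\|_2\lesssim(m+M)\,\eps_N.$$
We can take $N$ as large as we like. For each $\delta>0$ there is thus a time $t_\delta>0$ with
\begin{equation}\label{en3}
te'(t)+t\|\nabla z(t)\|_2^2\le\delta\qquad\text{for a.e. }t\in(0,t_\delta].
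\end{equation}

\textbf{(III)} Taking $\phi=z(t)$ in \eqref{neg}, we get $e(t)\le2M^2\sqrt t\,\|\nabla z(t)\|_2$. So \eqref{en3} leads to
$$te'(t)\le\delta-\frac{e(t)^2}{4M^4}\qquad\text{for a.e. }t\in(0,t_\delta].$$
Suppose that $e(t_1)^2>8M^4\delta$ for some $t_1\le t_\delta$. As long as $e^2\ge8M^4\delta$, we have $e'\le-\delta/t$. This condition therefore persists backwards in time, and $e(t)\ge e(t_1)+\delta\log(t_1/t)$ for all $t<t_1$. But $e$ is bounded. Hence $e^2\le8M^4\delta$ on $(0,t_\delta]$, and so $e(t)\to0$. By \eqref{interp} and \eqref{smooth}, also $t^{1/4}\|z(t)\|_4\lesssim M^{4/3}\|z(t)\|_2^{1/3}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{(I)} We first construct a local solution. Let $m=1+\|\omega_0\|$ and $\delta=(8c_1C_m^2)^{-1}$, with the constants from \eqref{bil} and Theorem~\ref{lin}. Using \eqref{as2}, we choose $N$ so large that $v:=v^N$ satisfies $\limsup_{t\to0}t^{1/4}\|u_S(t)-v(t)\|_4\le\delta/4$. This is an $(m,\rho)$-configuration for some $\rho>0$. By \eqref{cross}, there is $T_0\le\theta_m\rho^2$ such that
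\begin{equation}\label{small}
\|u_S-v\|_{\E_{T_0}}+\|Q(v,v)\|_{\E_{T_0}}\le\delta/2.
\end{equation}
For $T\le T_0$, the function $u=v+w$ is a mild solution on $(0,T]$ if and only if
$$w=\Phi(w):=(I-\calL_v)^{-1}\big(u_S-v+Q(v,v)+Q(w,w)\big).$$
Let $\Sigma_T$ be the closed ball in $\E_T$ with center $0$ and radius $2C_m\delta$. On $\Sigma_T$ we have
$$\|\Phi(w)\|_{\E_T}\le C_m(\delta+4c_1C_m^2\delta^2)\le2C_m\delta,$$
and $\Phi$ has the Lipschitz constant $4c_1C_m^2\delta=1/2$. So $\Phi$ has exactly one fixed point in $\Sigma_T$. This argument still works if $\delta/2$ is replaced by $\delta$ in \eqref{small}.

\textbf{(II)} Let $u_1$ and $u_2$ be mild solutions on $(0,T]$. By Proposition~\ref{short} and the choice of $N$, both $u_1-v$ and $u_2-v$ belong to $\Sigma_{T_1}$ for some small $T_1\le\min\{T,T_0\}$. Hence $u_1=u_2$ on $(0,T_1]$. On $[T_1,T]$ the solutions are bounded in $L_4$, and thus
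$$\|u_1(t)-u_2(t)\|_4\le C\int_{T_1}^t(t-s)^{-3/4}\|u_1(s)-u_2(s)\|_4\D s.$$
The singular Gronwall lemma gives $u_1=u_2$ on $(0,T]$.

\textbf{(III)} Let $u$ be the maximal mild solution, defined on $(0,T^*)$, and suppose that $T^*<\infty$. Put $z=u-u_S$ and $e=\|z\|_2^2$. From \eqref{en2}, \eqref{Lad} and Young's inequality we infer
$$e'+\|\nabla z\|_2^2\lesssim\|u_S\|_4^4\,(1+e).$$
Since $u_S$ is bounded in $L_4$ on $[T^*/2,T^*+1]$, the function $e$ is bounded and $\|\nabla z\|_2^2$ is integrable on $(T^*/2,T^*)$.

Take $t_0$ in this interval with $z(t_0)\in V$. For $t\ge t_0$, equation \eqref{mild} is equivalent to
$$u(t)=u_S(t)+S(t-t_0)z(t_0)-\int_{t_0}^tS(t-s)\dv(u\otimes u)(s)\D s.$$
By \eqref{Lad}, the sum of the first two terms is continuous in $L_4$ on $[t_0,t_0+1]$. It is bounded there by a number $\beta\ge1$ with $\beta^4\le C(1+\|\nabla z(t_0)\|_2^2)$, where $C$ does not depend on $t_0$. The bilinear term has norm $\lesssim h^{1/4}$ on $C([t_0,t_0+h];L_4)$. The contraction principle thus solves this equation for $h=c\beta^{-4}$ and a small absolute constant $c>0$. By maximality, $t_0+h\le T^*$. It follows that
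$$1+\|\nabla z(t_0)\|_2^2\ge\frac{c}{C(T^*-t_0)}\qquad\text{for a.e. }t_0\in(T^*/2,T^*),$$
which contradicts the integrability. Hence $T^*=\infty$, and (a) is proved. Assertions (b) and (c) follow from Lemmas~\ref{duh} and \ref{free} and Proposition~\ref{short}.

\textbf{(IV)} It remains to show (d). Lemma~\ref{free} gives $\|u_S-\wt u_S\|_{\E_T}\lesssim\eta$ for all $T$. If $\eta$ is small, Step~(I) therefore applies to $\wt u_S$ with the same $v$ and $T_0$. Comparing the two fixed points, we obtain
$$\|u-\wt u\|_{\E_{T_0}}\le2C_m\|u_S-\wt u_S\|_{\E_{T_0}}\le C\eta.$$
Let $T>T_0$ and $\gamma(t)=\|u(t)-\wt u(t)\|_4$. As long as $\gamma\le1$ on $[T_0,t]\subset[T_0,T]$, equation \eqref{mild} yields
$$\gamma(t)\le C\eta+C\int_{T_0}^t(t-s)^{-3/4}\gamma(s)\D s,$$
and hence $\gamma(t)\le C'\eta$, with constants depending only on $T$ and the data $(\omega_0,a,b)$. If $\eta$ is so small that $\gamma(T_0)<1$ and $C'\eta<1$, this bound holds on all of $[T_0,T]$ by continuity.
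\end{proof}

\begin{proof}[Proof of Corollary~\ref{BS}]
\textbf{(I)} In both cases Hardy's inequality $\|\psi/d\|_2\le C\|\nabla\psi\|_2$ holds for $\psi\in C_c^\infty(\Omega)$, see \cite{Anc86}. Let $W$ be the completion of $C_c^\infty(\Omega)$ with respect to $\|\nabla\psi\|_2$. Then $\nabla^\perp W\subset H$.

We have $k_y=\nabla^\perp\psi_y$ for a function $\psi_y$ which is radial about $y$ and vanishes outside $B(y,d(y)/2)$. It satisfies $\Delta\psi_y=\delta_y+h_y$, where $h_y$ also vanishes outside this ball and $|h_y|\lesssim d(y)^{-2}$. Hence $\|d\,h_y\|_2\lesssim1$. By Hardy's inequality, $h_y$ is bounded in $W'$, uniformly in $y$, and it depends continuously on $y$. The same is then true in $W$ for the solution $\varphi_y$ of $\Delta\varphi_y=-h_y$. Since $G_\Omega(\cdot,y)=\psi_y+\varphi_y$, assumption (D) holds with
$$a=a_0+\int_\Omega\nabla^\perp\varphi_y\D\omega_0(y)\in H.$$

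\textbf{(II)} Let $\Omega$ be bounded. Then $u_0\in H+L_{4/3}$ and $u_S(t)=S(t)u_0$. By Lemma~\ref{duh} and Theorem~\ref{main}, $u$ has the stated properties. Let $\wt u$ be another function with these properties, and set $w=\wt u-u_S-Q(\wt u,\wt u)$. Then $w\in L_{2,\loc}((0,\infty);V)$ solves $w'+Aw=0$, so that $w(t)=S(t-s)w(s)$ for $0<s<t$.

For $t\le1$ we have $\|w(t)\|_2\le C\|w(t)\|_4\le Ct^{-1/4}$. Using \eqref{S1}, we deduce $\|w'(t)\|_{V'}\le\|\nabla w(t)\|_2\le Ct^{-3/4}$. Thus $w(s)$ converges in $V'$ as $s\to0$. The limit vanishes on $\calD_\sigma$, by the initial condition and \eqref{neg}, and hence on $V$. It follows that $w=0$. So $\wt u$ is a mild solution, and $\wt u=u$ by Theorem~\ref{main}.
\end{proof}

\end{document}
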